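# Random Cayley graphs of the symmetric group with logarithmically many generators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the sum of $d$ independent uniform elements of a finite group and of their inverses, and we study its operator norm in all non-trivial irreducible representations simultaneously.

Our first result is that $O(\log n)$ random permutations generate an expanding Cayley graph of the symmetric group $\mathrm S_n$. The Alon–Roichman theorem requires order $n\log n$ of them. For an arbitrary finite group, the logarithm of the order in that theorem can be replaced by the logarithm of the number of conjugacy classes.

Our second result is that, for every $\varepsilon>0$, a bounded number of random permutations has a spectral gap in all irreducible representations of dimension between $2$ and $\exp(n^{1-\varepsilon})$. In particular, these permutations act as an expander on $k$-tuples for all $k\le n^{1-\varepsilon}$.

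The proofs treat one generator at a time and move the others into an operator-valued coefficient. Whether boundedly many generators suffice for the whole Cayley graph remains open.

## 1. Introduction

### 1.1 Motivation

Let $G$ be a finite group. Alon and Roichman [1] proved that $O(\log|G|)$ uniform random elements generate an expanding Cayley graph with high probability. Landau and Russell [17] and Loh and Schulman [20] replaced $|G|$ by the sum of the dimensions of the irreducible representations, which changes only the constant. Brailovskaya and van Handel [8] obtained sharp bounds for quasirandom groups when the number of generators exceeds a power of $\log |G|$.

The logarithm is necessary for abelian groups, but much less should be needed for groups that are far from abelian. For simple groups of Lie type and bounded rank, two random elements suffice, by Bourgain and Gamburd [7] and Breuillard, Green, Guralnick and Tao [9]. These proofs use product theorems that are not available for $\mathrm S_n$.

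Kassabov [16] constructed bounded generating sets of $\mathrm S_n$ that expand. Whether *random* generating sets do so is a well-known open problem, see [21, 22]. For two random generators, Helfgott, Seress and Zuk [15] proved a diameter bound of $n^2(\log n)^{O(1)}$. For a constant spectral gap, we know of no earlier bound on the number of generators better than $O(n\log n)$.

Progress has instead come from restricting the representations. Friedman, Joux, Roichman, Stern and Tillich [13] proved expansion on $k$-tuples for fixed $k$. Strong convergence [5, 11] gives the optimal gap in that setting, and Cassidy [10] extended it to $k\le n^\alpha$ for a small $\alpha>0$. A direct trace argument meets an obstacle at $k=\sqrt n$. It has to follow $k$ points along words of length at least $k$, and beyond $\sqrt n$ this reveals all the entries of the permutations.

This paper has two objectives. The first is to lower the number of generators needed for the whole Cayley graph from $n\log n$ to $\log n$. The second is to settle the question of expansion on $n^\alpha$-tuples, with boundedly many generators, for every exponent $\alpha<1$.

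### 1.2 Models and main results

Let $g_1,\dots,g_d$ be independent uniform elements of $G$. In the group algebra, we set
$$T=\sum_{i=1}^d(g_i+g_i^{-1}),\qquad \lambda=\frac1{2d}\max_{\pi\neq 1}\|\pi(T)\|,$$
where $\pi$ ranges over the non-trivial irreducible representations. Thus $\lambda$ is the largest modulus of a non-trivial eigenvalue of the simple random walk on the Cayley graph.

**Theorem 1.1.** *There is a numerical constant $C$ such that, for $G=\mathrm S_n$, $n\ge3$ and $d\le(\log n)^2$, with probability at least $1-1/n$,*
$$\lambda\le C\sqrt{\frac{\log n}{d}}.$$

Larger values of $d$ are handled by splitting the generators into blocks of size between $K\log n$ and $2K\log n$, with $K$ large. The value of $\lambda$ is at most a weighted average of its values for the blocks, and Markov's inequality bounds the proportion of bad blocks. We obtain the following.

**Corollary 1.2.** *For every $\varepsilon>0$ there is $C(\varepsilon)$ such that, if $G=\mathrm S_n$ and $d\ge C(\varepsilon)\log n$, then $\lambda\le\varepsilon$ with probability tending to $1$.*

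In particular, these Cayley graphs have diameter and mixing time $O(n\log n)$. Behind Theorem 1.1 is a bound, valid for all groups, in which the dimension enters through a double logarithm.

**Theorem 1.3.** *Let $\mathcal F$ be a non-empty set of non-trivial irreducible representations of a finite group $G$, all of dimension at most $N$. For $0<\varepsilon<1$, set $\Lambda=\log\big(3d|\mathcal F|\log(3N)/\varepsilon\big)$. There is a numerical constant $C$ such that, with probability at least $1-\varepsilon$,*
$$\max_{\pi\in\mathcal F}\|\pi(T)\|\le C\sqrt{d\Lambda}.$$

If $G$ has $\kappa$ conjugacy classes, then $\log\log|G|=O(\log\kappa)$ by a theorem of Pyber [23]. Hence $O(\log\kappa)$ random elements generate an expander, in every finite group. The double logarithm in Theorem 1.3 cannot be removed, see Remark 4.2.

We next turn to a bounded number of generators.

**Theorem 1.4.** *For every $\varepsilon>0$ there exist $d_0$ and $a>0$ such that the following holds for $G=\mathrm S_n$ and $d\ge d_0$, with probability tending to $1$. For every irreducible $\pi$ with $1<\dim\pi\le\exp(n^{1-\varepsilon})$,*
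$$\pi(2d-T)\ge a.$$

The action on $k$-tuples of distinct points has dimension at most $n^k$. It contains the trivial representation once, and it does not contain the sign if $k\le n-2$. Theorem 1.4, applied with $\varepsilon/2$, therefore shows that the Schreier graphs on $k$-tuples are expanders, simultaneously for all $k\le n^{1-\varepsilon}$.

These results stop short of the bounded-degree problem for the Cayley graph, because $d_0$ grows as $\varepsilon\to0$. Also, unlike the gap in [10], the gap in Theorem 1.4 is not optimal.

### Comparing this manuscript with [6]

Bordenave and Collins [6] bound expected high traces of non-backtracking operators whose coefficients lie in an arbitrary algebra of very large dimension. Since their estimates are uniform in the coefficients, they can be applied repeatedly, each time placing the remaining random matrices in the coefficient. This is how [6] treats tensor products, one leg at a time.

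Our proofs resemble that strategy, most closely in the expected high trace of Section 6, although we do not invoke the theorems of [6]. Two points differ.

1. Our coefficient is a function of $g_1,\dots,g_j$, and it acts on the same space as the new generator $g_{j+1}$.
2. What we propagate is not a norm. It is the proportion of large eigenvalues, which is at least squared at each round.

Several ingredients have known origins. Using Schur orthogonality against a small spectral subspace is in the spirit of Sarnak and Xue [25] and Gowers [14]. The drift in Section 3 resembles the barrier of Batson, Spielman and Srivastava [3]. Lemma 6.6 is an argument of Ihara–Bass type, compare [4]. The exposure of trajectories in Section 6 is the classical one, see [12, 13], and [26] for words with constants.

## 2. Overview of the proofs

Throughout, a *trace* $\tau$ is the normalized character of a finite-dimensional unitary representation, extended linearly to the group algebra. We write $\mathbb 1(H\ge u)$ for a spectral projection, so that $\tau(\mathbb 1(H\ge u))$ is a proportion of eigenvalues. We use repeatedly that $\tau(PQ)\le\tau(AB)$ when $0\le P\le A$ and $0\le Q\le B$.

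### 2.1 Overview of Theorems 1.1 and 1.3

**Step 1: adding one generator.** Let $P$ project on the top eigenvalues of a partial sum, down to a distance $\delta$ below a given threshold. Adding $g+g^{-1}$ raises these eigenvalues by at most $O(1/\delta)$, except for a proportion of order $\delta^2\tau(PgPg^{-1})$.

**Step 2: squaring.** In an irreducible representation, $\mathbf E_g\,\tau(PgPg^{-1})=\tau(P)^2$. So raising the threshold by $\delta$ squares the proportion of eigenvalues above it, up to polynomial factors. After $J\approx\log\log N$ squarings the proportion is below $1/N$, hence zero. The threshold has moved by $O(d/\delta+J\delta)$, which is $O(\sqrt{dJ})$ for the best $\delta$.

**Step 3: many representations.** The group $\mathrm S_n$ has $e^{\Theta(\sqrt n)}$ irreducible representations, too many for a union bound in the first squarings. We perform those squarings in the action on tuples, whose character dominates many irreducible characters at once.

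### 2.2 Overview of Theorem 1.4

With boundedly many generators we can afford only boundedly many rounds. We therefore use the new generator $M$ times, where $M$ is a small power of $n$. The coefficient is the heat kernel of the earlier generators, with the permutations that have many fixed points deleted. This deletion makes the words non-backtracking. The expected high trace then multiplies the admissible length of the tuples by $M$.

## 3. A squaring inequality for spectral counts

This section is deterministic, and $\tau$ is any trace.

**Lemma 3.1.** *Let $H$ be self-adjoint, $g$ unitary and $S=\pm(g+g^{-1})$. Let $\delta\ge4$, $\theta\in\mathbb R$ and $P=\mathbb 1(H\ge\theta-\delta)$. Then*
$$\tau\big(\mathbb 1(H+S\ge\theta)\big)\le\tau\big(\mathbb 1(H\ge\theta-9/\delta)\big)+4\delta^2\,\tau(PgPg^{-1}).$$

*Proof.* Set $Q=1-P$. Since $\|S\|\le2$, every vector $\xi$ satisfies
$$\langle\xi,S\xi\rangle\le\langle P\xi,SP\xi\rangle+4\|P\xi\|\|Q\xi\|+2\|Q\xi\|^2\le\langle P\xi,SP\xi\rangle+\frac8\delta\|P\xi\|^2+\delta\|Q\xi\|^2 .$$
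We used $4xy\le 8x^2/\delta+\delta y^2/2$ and $\delta/2+2\le\delta$.

The projections $P_1=\mathbb 1(H\ge\theta-9/\delta)$ and $P_2=\mathbb 1(PSP>1/\delta)$ lie below $P$. If $\xi\ne0$ is in the kernel of both, then so is $P\xi$, and$$\langle\xi,(H+S)\xi\rangle<\Big(\theta-\frac9\delta+\frac1\delta+\frac8\delta\Big)\|P\xi\|^2+(\theta-\delta+\delta)\|Q\xi\|^2=\theta\|\xi\|^2 .$$
The rank of $\mathbb 1(H+S\ge\theta)$ is therefore at most the sum of the ranks of $P_1$ and $P_2$. Finally,
$$\tau(P_2)\le\delta^2\tau\big((PSP)^2\big)\le4\delta^2\tau(PgPg^{-1}),$$
by the triangle inequality for the Hilbert–Schmidt norm. ∎

We absorb the shifts $9/\delta$ in a drift. Fix $\delta\ge4$ and a sign $s\in\{\pm1\}$. For $0\le j\le d$, set
$$T_j=\sum_{i\le j}(g_i+g_i^{-1}),\qquad H_j=sT_j-\frac{9j}{\delta}.$$
For $\beta>0$, define
$$Z_\tau(\beta)=\max_{0\le j\le d}\tau\big(e^{\beta H_j}\big),\qquad Y_\tau(\beta)=\sum_{j=1}^d\tau\big(e^{\beta H_{j-1}}g_je^{\beta H_{j-1}}g_j^{-1}\big).$$
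Since $H_0=0$, we have $Z_\tau(\beta)\ge1$.

**Proposition 3.2.** *We have $Z_\tau(2\beta)\le1+16\beta d\delta^2e^{2\beta\delta}\,Y_\tau(\beta)$.*

*Proof.* For $u>0$, let $N_j(u)=\tau(\mathbb 1(H_j\ge u))$, so that $N_0(u)=0$. Apply Lemma 3.1 with $H=H_{j-1}$, $g=g_j$ and $\theta=u+9/\delta$. The projection $P$ of that lemma is at most $e^{\beta(H_{j-1}-u+\delta)}$. Hence
$$N_j(u)\le N_{j-1}(u)+4\delta^2e^{-2\beta(u-\delta)}\,\tau\big(e^{\beta H_{j-1}}g_je^{\beta H_{j-1}}g_j^{-1}\big).$$
Summing, we get $N_j(u)\le4\delta^2e^{-2\beta(u-\delta)}Y_\tau(\beta)$. As $H_j\le2d$,
$$\tau\big(e^{2\beta H_j}\big)\le1+\int_0^{2d}2\beta e^{2\beta u}N_j(u)\,du,$$
and the claim follows. ∎

The next lemma records the effect of iterating.

**Lemma 3.3.** *Let $\beta,K>0$ with $\beta K\ge1$, and set $\beta_r=2^r\beta$. Assume that $z_0,\dots,z_J\ge1$ satisfy $z_{r+1}\le1+\beta_rKe^{2\beta_r(\delta+1)}z_r^2$ for all $r<J$. Then*
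$$\frac{\log z_J}{\beta_J}\le\frac{\log z_0}{\beta}+J(\delta+1)+\frac{\log(4\beta K)}{\beta}.$$

*Proof.* The assumption gives
$$\frac{\log z_{r+1}}{\beta_{r+1}}\le\frac{\log z_r}{\beta_r}+\delta+1+\frac{\log(2\beta K)+r\log2}{2^{r+1}\beta}.$$
Sum over $r$, using $\sum_{r\ge0}2^{-r-1}=\sum_{r\ge0}r2^{-r-1}=1$. ∎

## 4. Irreducible representations

Let $\tau_\pi$ be the trace of an irreducible representation $\pi$, and write $Z_\pi,Y_\pi$ for the corresponding quantities. If $g$ is uniform and $A$ is fixed, Schur's lemma gives $\mathbf E\,\pi(gAg^{-1})=\tau_\pi(A)\,1$. Thus
$$\mathbf E\,\tau_\pi(AgAg^{-1})=\tau_\pi(A)^2. \tag{4.1}$$

### 4.1 Main technical result: proof of Theorem 1.3

**Proposition 4.1.** *Let $\beta\ge1/d$ and $R\ge1$ be deterministic, and let $J$ be an integer with $2^J\beta\ge\log\dim\pi$. With probability at least $1-Jd^2/R$, the largest eigenvalue of $\pi(sT)$ is at most*
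$$\frac{9d}{\delta}+\frac{\log Z_\pi(\beta)}{\beta}+J(\delta+1)+\frac{\log(64\beta d\delta^2R)}{\beta}+1 .$$

*Proof.* Set $\beta_r=2^r\beta$. The operator $H_{j-1}$ is independent of $g_j$. By (4.1) and the conditional Markov inequality, the $j$-th term of $Y_\pi(\beta_r)$ is at most $(R/d)\,\tau_\pi(e^{\beta_rH_{j-1}})^2$, except with probability $d/R$.

So, with probability at least $1-Jd^2/R$, we have $Y_\pi(\beta_r)\le R\,Z_\pi(\beta_r)^2$ for all $r<J$. By Proposition 3.2, Lemma 3.3 then applies to $z_r=Z_\pi(\beta_r)$ with $K=16d\delta^2R$. It remains to note that the largest eigenvalue of $\pi(H_d)$ is at most $(\log Z_\pi(\beta_J)+\log\dim\pi)/\beta_J$. ∎

To start the iteration we use the argument of Ahlswede and Winter [2]. Let $\pi$ be non-trivial and $S=s(g+g^{-1})$ with $g$ uniform. By convexity, $e^{\beta S}\le\cosh(2\beta)+\frac12\sinh(2\beta)S$, and $\mathbf E\,\pi(S)=0$. The Golden–Thompson inequality and induction on $j$ give
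$$\mathbf E\,\tau_\pi\big(e^{\beta sT_j}\big)\le\cosh(2\beta)^j\le e^{2\beta^2j}. \tag{4.2}$$

*Proof of Theorem 1.3.* We have $\Lambda\ge1$. We may assume $\Lambda\le d$, since $\|\pi(T)\|\le2d$. Set
$$\delta=4\sqrt{d/\Lambda},\qquad\beta=\sqrt{\Lambda/d},\qquad R=e^{4\Lambda},\qquad J=\lceil\log_2(d\log(3N))\rceil .$$
Then $J\le3\Lambda$ and $2^J\beta\ge\log N$.

For given $\pi\in\mathcal F$ and $s$, inequality (4.2) shows that $Z_\pi(\beta)\le Re^{2\Lambda}$, except with probability $d/R$. Each term in the bound of Proposition 4.1 is then $O(\sqrt{d\Lambda})$. Over all $\pi$ and both signs, the probability of failure is at most $2|\mathcal F|(J+1)d^2/R\le\varepsilon$. ∎

**Remark 4.2.** The double logarithm is necessary. Let $G$ be the affine group of $\mathbb F_p$, acting on functions of mean zero, which is an irreducible representation. Let $x\mapsto a_ix+b_i$, $i\le d$, be any elements of $G$.

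Fix an integer $L\geq 1$ and put $B=\{0,\dots,L-1\}^d$. Take $v$ uniform in $B$ and $u_{\alpha,i}$ uniform in $\{1,\dots,L\}$, all independent. Let $\nu$ be the law of
$$\sum_{\alpha\in B}\sum_{i\le d}u_{\alpha,i}\,a^{\alpha-v}b_i,\qquad\text{where } a^\gamma=\prod_ia_i^{\gamma_i}.$$
Multiplying by $a_i$ shifts $v_i$ by one, and adding $b_i$ shifts $u_{v,i}$ by one. So each generator moves $\nu$ by at most $2/L$ in total variation.

The support of $\nu$ has at most $L^{d+dL^d}$ points. This is at most $p/L$ when $d\le c(L)\log\log p$. Testing against $\sqrt\nu$ then gives $\|\pi(T)\|\ge2d(1-3/L)$.

## 5. Extension to all representations of the symmetric group

From now on $G=\mathrm S_n$, acting on the right on $\{1,\dots,n\}$. Let $f(h)$ be the proportion of fixed points of $h$. For an integer $k\ge1$,
$$\tau_k(h)=f(h)^k$$
is the trace of the action on $\{1,\dots,n\}^k$. It equals the probability that $k$ independent uniform points are all fixed by $h$. If $A$ has non-negative coefficients, then $\tau_k(A)$ is non-increasing in $k$.

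### 5.1 Two estimates on traces

The first estimate replaces (4.1) for the reducible trace $\tau_k$.

**Lemma 5.1.** *If $g$ is uniform and $k\le n/8$, then for all $h,h'\in\mathrm S_n$,*
$$\mathbf E\,\tau_k(hgh'g^{-1})\le\big(f(h)f(h')+10k/n\big)^k .$$

*Proof.* A point $x$ is fixed if and only if $xhgh'=xg$. Draw the $k$ points one at a time, and for each point $x$ reveal $g$ at $x$ and at $xh$. Given the past, the probability that $g$ is already known at $x$ or at $xh$ is at most $4k/n$. Suppose that this does not happen.

- If $xh=x$, which has probability at most $f(h)$, we need $xg$ to be fixed by $h'$. This has probability at most $f(h')n/(n-2k)\le f(h')+3k/n$.
- If $xh\ne x$, we need $xhg$ to take a prescribed value. This has probability at most $2/n$.

Each point is thus fixed with conditional probability at most $f(h)f(h')+10k/n$. ∎

The *level* of the irreducible representation with partition $\mu$ is $m=n-\max(\mu_1,\mu_1')$, where $\mu'$ is the conjugate partition. The number of representations of level $m$ is at most twice the number of partitions of $m$, hence at most $2e^{3\sqrt m}$.

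Roichman [24] proved that there are numerical constants $b>0$ and $0<q<1$ such that, for $n\ge5$ and $\pi$ of level $m$,
$$|\tau_\pi(h)|\le\max(1-m/n,\,q)^{\,bn(1-f(h))} .$$
The right-hand side is at most $e^{-2c_0m(1-f(h))}$ for a numerical constant $c_0>0$. We have $e^{-2(1-f)}\le f$ for $1/2\le f\le1$. Treating $f(h)<1/2$ separately, we obtain our second estimate:
$$|\tau_\pi(h)|\le\tau_k(h)+e^{-k}\qquad\text{for all }1\le k\le c_0m. \tag{5.1}$$

### 5.2 Proof of Theorem 1.1

Write $\ell=\log n$. Since $\lambda\le1$, we may assume that $n$ is large and that $\ell\le d\le\ell^2$. All implied constants are numerical. Set
$$\delta=4\sqrt{d/\ell},\qquad\beta_r=2^r\sqrt{\ell/d},\qquad k_r=\lceil3\beta_rd\rceil,\qquad R=n^4 .$$
Let $r_*=O(\ell)$ be the largest $r$ such that $k_r\le n^{2/3}$.

**Low levels.** At most $n^4$ representations have level at most $\ell^2$. Apply Theorem 1.3 to the non-trivial ones, with $\varepsilon=n^{-2}$ and $N=n!$. Then $\Lambda=O(\ell)$, so all of them satisfy $\|\pi(T)\|=O(\sqrt{d\ell})$, except with probability $n^{-2}$.

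**Squaring on tuples.** Take $s=+1$ and define $z_r=Z_{\tau_{k_r}}(\beta_r)$. We claim that, except with probability $n^{-2}$,
$$\log z_r=O\big(\beta_r\sqrt{d\ell}\big)\qquad\text{for all }r\le r_*. \tag{5.2}$$

We start with $r=0$. The weight of the trivial representation in $\tau_k$ is $\mathbf E\,\tau_k(g)$. Revealing $g$ one point at a time shows that it is at most $(2k/n)^k$. Applying (4.2) to the other irreducible components, we find
$$\mathbf E\,\tau_{k_0}\big(e^{\beta_0T_j}\big)\le e^{2\ell}+e^{2\beta_0d}(2k_0/n)^{k_0}\le2n^2 .$$
Thus $z_0\le2n^2R$, except with probability $d/R$.

Next let $r<r_*$, $k=k_{r+1}$ and $A=e^{\beta_rH_{j-1}}$. The coefficients of $A$ are non-negative, and their sum is at most $e^{2\beta_rd}$. Separating the cases $x\ge1/4$ and $x<1/4$, we have for all $x\in[0,1]$
$$(x+10k/n)^k\le e^{40k^2/n}x^k+2^{-k}.$$
By Lemma 5.1, conditionally on $g_1,\dots,g_{j-1}$,
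$$\mathbf E\,\tau_k(Ag_jAg_j^{-1})\le e^{40k^2/n}\tau_k(A)^2+2^{-k}e^{4\beta_rd}\le e^{\beta_r}\tau_{k_r}(A)^2+1 .$$
The last step uses $k\ge6\beta_rd$, together with $k^2/n=O(\beta_r\,d\,n^{-1/3})=o(\beta_r)$.

By the conditional Markov inequality, $Y_{\tau_k}(\beta_r)\le Re^{\beta_r}z_r^2$ for all $r<r_*$, except with probability $2r_*d^2/R$. Proposition 3.2, applied to the trace $\tau_{k_{r+1}}$, now verifies the assumption of Lemma 3.3 with $K=16d\delta^2R$. That lemma gives (5.2).

**High levels.** Let $\pi$ have level $m>\ell^2$. Let $r\le r_*$ be the largest index with $k_r\le c_0m$. It exists because $k_0=O(\ell^{3/2})$. By maximality,
$$\frac1{\beta_r}=O\Big(\frac{d}{\min(m,n^{2/3})}\Big).$$

For either sign $s$, the coefficients of $e^{\beta_rsT_j}$ are bounded in modulus by those of $e^{\beta_rT_j}$. So (5.1) gives, for either sign,
$$Z_\pi(\beta_r)\le z_r+e^{-k_r}e^{2\beta_rd}\le2z_r .$$

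We apply Proposition 4.1 with $\beta=\beta_r$, with $J=\lceil\log_2(dn^2)\rceil=O(\ell)$, and with $R_m=n^4e^{3\sqrt m}$ in place of $R$. On the event (5.2), it yields
$$\|\pi(T)\|=O\Big(\sqrt{d\ell}+\frac{d(\ell+\sqrt m)}{\min(m,n^{2/3})}\Big)=O\big(\sqrt{d\ell}+d/\ell\big)=O\big(\sqrt{d\ell}\big).$$
Summed over signs, levels and representations, the probability of failure is at most
$$\sum_{m\le n}4e^{3\sqrt m}\,\frac{Jd^2}{R_m}\le n^{-2}.$$
This proves Theorem 1.1. ∎

## 6. Expected high trace method

We now take an infinite sequence of independent uniform permutations, and set
$$\Delta_j=\sum_{i\le j}(2-g_i-g_i^{-1}).$$
These operators are non-negative and non-decreasing in $j$.

For $0<\alpha<1$ and $0<c\le1$, we say that $\mathcal H(\alpha,c)$ holds if there exist $j$ and $0<a\le1$, independent of $n$, such that with probability tending to $1$,
$$\tau_k\big(\mathbb 1(\Delta_j\le a)\big)\le n^{-ck}\qquad\text{for all }1\le k\le n^\alpha .$$
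By Markov's inequality and a sum over $k$, it suffices to bound the expectation of the left-hand side by $C^kn^{-c'k}$ for some $c'>c$. This expectation may be conditional on earlier generators, on an event of probability tending to $1$.

### 6.1 Main technical result: proof of Theorem 1.4

**Proposition 6.1.** *For every $\alpha<1$ there is $c>0$ such that $\mathcal H(\alpha,c)$ holds.*

We first show how Theorem 1.4 follows. This needs two preliminary observations.

**Lemma 6.2.** *Let $0<b\le1$ and $g=g_{j+1}$. Set $P=\mathbb 1(\Delta_j\le b)$, $P'=gPg^{-1}$ and $\Pi=\mathbb 1(\Delta_{j+1}\le10^{-4}b)$. In any unitary representation, every $\xi$ in the range of $\Pi$ satisfies*
$$\|\xi-P\xi\|\le\|\xi\|/10,\qquad\|\xi-P'\xi\|\le\|\xi\|/10 .$$
*Consequently, $\tau(\Pi)\le2\tau(PP')$ for every trace $\tau$.*

*Proof.* Let $\|\xi\|=1$. Then $\langle\xi,\Delta_j\xi\rangle+\|g^{-1}\xi-\xi\|^2\le10^{-4}b$. Hence $\|\xi-P\xi\|\le10^{-2}$, and $\|\xi-P'\xi\|=\|(1-P)g^{-1}\xi\|\le2\cdot10^{-2}$. It follows that $\langle\xi,PP'P\xi\rangle=\|P'P\xi\|^2\ge1/2$. Summing over an orthonormal basis of the range of $\Pi$ gives the last claim. ∎

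For the second observation, suppose that the event in $\mathcal H(\alpha,c)$ holds with constants $j,a$. For $k\le n^\alpha$, define
$$A=\exp\Big(-\frac{k\log n}{a}\,\Delta_j\Big),\qquad P=\mathbb 1\Big(\Delta_j\le\frac{ac}{100}\Big). \tag{6.1}$$
The heat kernel $A$ is a symmetric probability measure on $\mathrm S_n$, and $0\le A\le1$ as an operator. By functional calculus,
$$A\ge n^{-ck/100}P,\qquad\tau_k(A^2)\le\tau_k(A)\le n^{-ck}+n^{-k}\le2n^{-ck}. \tag{6.2}$$
Call a permutation $h$ *degenerate* if $f(h)>n^{-c/2}$. By (6.2) and Markov's inequality,
$$\text{the degenerate permutations have mass at most }2n^{-ck/2}\text{ under both }A\text{ and }A^2. \tag{6.3}$$

*Proof of Theorem 1.4.* We use two published results on $\mathrm S_n$.

- Larsen and Shalev [18, Theorem 1.3]: if $h$ has at most $F\ge1$ fixed points, then $|\tau_\pi(h)|\le(\dim\pi)^{-\log(n/F)/(2\log n)+o(1)}$, uniformly as $n\to\infty$.
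- Liebeck and Shalev [19]: for fixed $t>0$, the sum of $(\dim\pi)^{-t}$ over the irreducible $\pi$ of dimension larger than $1$ tends to $0$.

We may assume $\varepsilon<1$. Let $c$ be such that $\mathcal H(1-\varepsilon,c)$ holds, and work on the corresponding event. Let $\pi$ have dimension $N$, with $1<N\le\exp(n^{1-\varepsilon})$. For $n\ge5$ we have $N\ge n-1$. Take $k=\lceil\log N/\log n\rceil$, so that $k\le n^{1-\varepsilon}$ and $N\le n^k\le N^3$.

For large $n$, every non-degenerate $h$ satisfies $|\tau_\pi(h)|\le N^{-c/6}$. With $A$ and $P$ as in (6.1), the bounds (6.2) and (6.3) give
$$\tau_\pi(P)\le N^{3c/100}\big(N^{-c/6}+2N^{-c/2}\big)\le N^{-c/10}.$$

Suppose now that, for some $j$, some $b\le1$ and some $\gamma\ge c/10$, we have $\tau_\pi(\mathbb 1(\Delta_j\le b))\le N^{-\gamma}$ for all these $\pi$. By Lemma 6.2, (4.1) and Markov's inequality,
$$\tau_\pi\big(\mathbb 1(\Delta_{j+1}\le10^{-4}b)\big)\le2N^{-2\gamma+c/50}\le N^{-3\gamma/2},$$
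except with conditional probability $N^{-c/50}$. The sum of these probabilities over $\pi$ tends to $0$.

After a bounded number of such steps the exponent exceeds $1$, and the spectral projection must then vanish. Since $\Delta_d=2d-T$ is non-decreasing in $d$, the theorem follows. ∎

### 6.2 Proof of Proposition 6.1

The proof is an induction based on three lemmas.

**Lemma 6.3.** *$\mathcal H(1/4,1/10)$ holds.*

*Proof.* Let $w\ne1$ be a reduced word of length $l$ in $g_1,g_2$. Follow $k$ independent uniform points along $w$, revealing the permutations as needed. A trajectory that meets no previously seen point does not return to its start. Therefore $\mathbf E\,\tau_k(w)\le(8kl^2/n)^k$, a bound that is trivial unless $k(l+1)\le n/2$.

By Kesten's bound, the simple random walk on the free group of rank two is at the identity at time $2t$ with probability at most $(3/4)^t$. For $k\le n^{1/4}$ and $t=\lceil k\log n\rceil$, we get for large $n$
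$$\mathbf E\,\tau_k\big((1-\Delta_2/4)^{2t}\big)\le(3/4)^t+(32kt^2/n)^k\le2n^{-k/5}.$$
On the range of $\mathbb 1(\Delta_2\le1/100)$, the non-negative operator $(1-\Delta_2/4)^{2t}$ is at least $n^{-k/50}$. The claim follows. ∎

**Lemma 6.4.** *If $c\le(1-\alpha)/2$, then $\mathcal H(\alpha,c)$ implies $\mathcal H(\alpha,c')$ with $c'=\min\big(3c/2,(1-\alpha)/2\big)$.*

*Proof.* Take $A,P$ as in (6.1), and $g,\Pi$ as in Lemma 6.2 with $b=ac/100$. By Lemma 5.1, (6.2) and the inequality $(x+y)^k\le(2x)^k+(2y)^k$,
$$\mathbf E_g\,\tau_k(\Pi)\le2n^{ck/50}\,\mathbf E_g\,\tau_k(AgAg^{-1})\le2n^{ck/50}\Big(4\cdot2^kn^{-2ck}+(20n^{\alpha-1})^k\Big).$$
Both $2c-c/50$ and $1-\alpha-c/50$ exceed $c'$. ∎

**Lemma 6.5.** *If $c=(1-\alpha)/2$, then $\mathcal H(\alpha,c)$ implies $\mathcal H(\alpha+c/5,\,c/10)$.*

Proposition 6.1 follows from these three lemmas. Start from Lemma 6.3. Finitely many applications of Lemma 6.4 bring $c$ to $(1-\alpha)/2$, and Lemma 6.5 then multiplies $1-\alpha$ by $9/10$. Repeating this, we reach any exponent smaller than $1$.

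It remains to prove Lemma 6.5, which occupies the rest of the paper.

### 6.3 A non-backtracking operator

The next lemma converts the almost invariant vectors of Lemma 6.2 into eigenvalues of a product. The operators in the product need not be positive, which is what will allow us to delete the degenerate permutations.

**Lemma 6.6.** *Let $P,P',\Pi$ and $g$ be as in Lemma 6.2, in a representation of dimension $N$. Let $B$ be self-adjoint with $B\ge\rho P-\eta$, where $0\le\eta<\rho/20$. Set $X=BgBg^{-1}$. Then, for every integer $M\ge1$,*
$$\tau(\Pi)\le(4/\rho)^{4M}\,\tau\big(X^M(X^M)^*\big).$$

*Proof.* Let $r$ be the rank of $\Pi$ and $B'=gBg^{-1}$. For $z>0$, consider the Hermitian matrix
$$F(z)=\begin{pmatrix}B&-z\\-z&B'\end{pmatrix},\qquad\det F(z)=\det(X-z^2).$$
For large $z$ it has exactly $N$ positive eigenvalues.

We claim that $F(\rho/4)$ is positive definite on the vectors $(\xi+v,\xi-v)$, where $\xi$ is in the range of $\Pi$ and $v$ is arbitrary. At such a vector, its quadratic form is at least
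$$\rho\big(\|P(\xi+v)\|^2+\|P'(\xi-v)\|^2\big)+\frac\rho2\big(\|v\|^2-\|\xi\|^2\big)-2\eta\big(\|v\|^2+\|\xi\|^2\big). \tag{6.4}$$
If $v\ne0$ and $\|v\|\ge2\|\xi\|$, this is at least $(3\rho/8-5\eta/2)\|v\|^2>0$.

If $\|v\|<2\|\xi\|$, then Lemma 6.2 gives
$$\operatorname{Re}\big(\langle\xi,P(\xi+v)\rangle+\langle\xi,P'(\xi-v)\rangle\big)\ge1.98\|\xi\|^2-\|(P-P')\xi\|\,\|v\|\ge1.5\|\xi\|^2 .$$
Hence $\|P(\xi+v)\|^2+\|P'(\xi-v)\|^2\ge\|\xi\|^2$, and (6.4) is at least $(\rho/2-10\eta)\|\xi\|^2>0$. This proves the claim.

So $F(\rho/4)$ has at least $N+r$ positive eigenvalues, and at least $r$ of them cross zero as $z$ increases. At each $z$, the determinant vanishes to order at least $\dim\ker F(z)$. Therefore $X$ has at least $r$ real eigenvalues larger than $(\rho/4)^2$, counted with algebraic multiplicity.

We conclude by Schur's inequality: the sum of the squared moduli of the eigenvalues of $X^M$ is at most its squared Hilbert–Schmidt norm. ∎

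We next estimate the expected trace of the words that occur in $X^M(X^M)^*$. For $\mathbf h=(h_1,\dots,h_{2M})$, write
$$W(\mathbf h)=h_1gh_2g^{-1}h_3g\cdots h_{2M}g^{-1}.$$

**Lemma 6.7.** *Let $g$ be uniform and $\varphi>0$. Assume that $f(h_i)\le\varphi$ and $f(h_i')\le\varphi$ for all $i$, and that $f(h_{i_0}h_{i_0}'^{-1})\le\varphi$ for some $i_0$. Then, for a numerical constant $C$,*
$$\mathbf E\,\tau_k\big(W(\mathbf h)W(\mathbf h')^{-1}\big)\le\big(CM(\varphi+Mk/n)\big)^k .$$

*Proof.* We may assume $Mk\le n/30$, since the bound is otherwise trivial. The left-hand side is the probability that $xW(\mathbf h)=xW(\mathbf h')$ for each of $k$ independent uniform points $x$. We treat these points in turn. For each one, we follow its two trajectories in parallel and reveal $g$ as needed. Call the starting point, and each newly revealed value of $g^{\pm1}$, a *draw*.

We maintain a set $V$ of seen points, common to all $k$ explorations. Consider a draw $y$ to which $h_i$ or $h_i'$ is to be applied next. We call it *bad* if one of the following holds:

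- one of $y$, $yh_i$, $yh_i'$ already belongs to $V$;
- $yh_i=y$ or $yh_i'=y$;
- $i=i_0$ and $yh_i=yh_i'$.

We then add $y$, $yh_i$ and $yh_i'$ to $V$. A draw at the end of a trajectory is bad if it belongs to $V$, and it is then added to $V$. We stop the exploration of a starting point at its first bad draw.

Each exploration has at most $4M+1$ draws, so $|V|\le15Mk$ at all times. Given the past, a draw is uniform on a set of at least $n-|V|$ points. It is therefore bad with probability at most
$$\frac{3|V|+3\varphi n}{n-|V|}=O(\varphi+Mk/n).$$

Suppose that an exploration has no bad draw. Then $g^{\pm1}$ is always applied at a point that lies on no previously revealed edge of $g$. The only exception occurs while the two trajectories still coincide, in which case they share the draw. They separate at step $i_0$ at the latest. From then on their draws are distinct, so they end at different points.

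Thus $xW(\mathbf h)=xW(\mathbf h')$ requires a bad draw. Given the earlier explorations, this has probability $O(M(\varphi+Mk/n))$. ∎

All the ingredients for Lemma 6.5 are now available.

*Proof of Lemma 6.5.* Work on the event in $\mathcal H(\alpha,c)$, and let $k\le n^{\alpha+c/5}$. Set
$$M=\big\lceil k/\lfloor n^\alpha\rfloor\big\rceil,\qquad k'=\lceil k/M\rceil .$$
For large $n$, we have $M\le\min(k,2n^{c/5})$, $k'\le n^\alpha$ and $k\le k'M\le2k$.

Let $A$ and $P$ be given by (6.1) with $k'$ in place of $k$. Let $g$ and $\Pi$ be as in Lemma 6.2 with $b=ac/100$. Note that $\Pi$ does not depend on $k$.

Let $B$ be the restriction of the measure $A$ to the non-degenerate permutations. It is self-adjoint, because $f(h)=f(h^{-1})$. By (6.2) and (6.3), in every unitary representation,
$$B\ge\rho P-\eta,\qquad\text{with }\rho=n^{-ck'/100}\text{ and }\eta=2n^{-ck'/2}.$$
For large $n$, Lemma 6.6 therefore applies to the trace $\tau_k$.

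Expanding the product, $X^M(X^M)^*$ is the sum of the elements $W(\mathbf h)W(\mathbf h')^{-1}$ with weights $\prod_iB(h_i)B(h_i')$. The total weight is at most $1$. Under $A\otimes A$, the product $hh'^{-1}$ has law $A^2$. By (6.3), the terms in which all $2M$ products $h_ih_i'^{-1}$ are degenerate have total weight at most $\eta^{2M}$. Every other term satisfies the assumptions of Lemma 6.7 with $\varphi=n^{-c/2}$. Hence
$$\mathbf E_g\,\tau_k(\Pi)\le(4/\rho)^{4M}\Big(\eta^{2M}+\big(CM(n^{-c/2}+Mk/n)\big)^k\Big).$$

Using $1-\alpha=2c$, we have the four bounds
$$(4/\rho)^{4M}\le256^kn^{0.08ck},\qquad\eta^{2M}\le4^kn^{-ck},\qquad Mn^{-c/2}\le2n^{-0.3c},\qquad M^2k/n\le4n^{-1.4c}.$$
It follows that $\mathbf E_g\,\tau_k(\Pi)\le C'^{\,k}n^{-0.22ck}$ for a numerical constant $C'$. This gives $\mathcal H(\alpha+c/5,c/10)$. ∎

## References

[1] N. Alon and Y. Roichman. Random Cayley graphs and expanders. *Random Structures Algorithms* 5 (1994).

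[2] R. Ahlswede and A. Winter. Strong converse for identification via quantum channels. *IEEE Trans. Inform. Theory* 48 (2002).

[3] J. Batson, D. Spielman and N. Srivastava. Twice-Ramanujan sparsifiers. *SIAM J. Comput.* 41 (2012).

[4] F. Benaych-Georges, C. Bordenave and A. Knowles. Spectral radii of sparse random matrices. *Ann. Inst. Henri Poincaré Probab. Stat.* 56 (2020).

[5] C. Bordenave and B. Collins. Eigenvalues of random lifts and polynomials of random permutation matrices. *Ann. of Math.* 190 (2019).

[6] C. Bordenave and B. Collins. Norm of matrix-valued polynomials in random unitaries and permutations. arXiv:2304.05714.

[7] J. Bourgain and A. Gamburd. Uniform expansion bounds for Cayley graphs of $\mathrm{SL}_2(\mathbb F_p)$. *Ann. of Math.* 167 (2008).

[8] T. Brailovskaya and R. van Handel. Universality and sharp matrix concentration inequalities. *Geom. Funct. Anal.* 34 (2024).

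[9] E. Breuillard, B. Green, R. Guralnick and T. Tao. Expansion in finite simple groups of Lie type. *J. Eur. Math. Soc.* 17 (2015).

[10] E. Cassidy. Random permutations acting on $k$-tuples have near-optimal spectral gap and $k=\mathrm{poly}(n)$. arXiv:2412.13941.

[11] C.-F. Chen, J. Garza-Vargas, J. Tropp and R. van Handel. A new approach to strong convergence. arXiv:2405.16026.

[12] A. Broder and E. Shamir. On the second eigenvalue of random regular graphs. *Proc. 28th FOCS* (1987).

[13] J. Friedman, A. Joux, Y. Roichman, J. Stern and J.-P. Tillich. The action of a few permutations on $r$-tuples is quickly transitive. *Random Structures Algorithms* 12 (1998).

[14] W. T. Gowers. Quasirandom groups. *Combin. Probab. Comput.* 17 (2008).

[15] H. Helfgott, Á. Seress and A. Zuk. Random generators of the symmetric group: diameter, mixing time and spectral gap. *J. Algebra* 421 (2015).

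[16] M. Kassabov. Symmetric groups and expander graphs. *Invent. Math.* 170 (2007).

[17] Z. Landau and A. Russell. Random Cayley graphs are expanders: a simple proof of the Alon–Roichman theorem. *Electron. J. Combin.* 11 (2004).

[18] M. Larsen and A. Shalev. Characters of symmetric groups: sharp bounds and applications. *Invent. Math.* 174 (2008).

[19] M. Liebeck and A. Shalev. Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks. *J. Algebra* 276 (2004).

[20] P.-S. Loh and L. Schulman. Improved expansion of random Cayley graphs. *Discrete Math. Theor. Comput. Sci.* 6 (2004).

[21] A. Lubotzky. Expander graphs in pure and applied mathematics. *Bull. Amer. Math. Soc.* 49 (2012).

[22] M. Magee. Strong convergence of unitary and permutation representations of discrete groups. arXiv:2503.21619.

[23] L. Pyber. Finite groups have many conjugacy classes. *J. London Math. Soc.* 46 (1992).

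[24] Y. Roichman. Upper bound on the characters of the symmetric groups. *Invent. Math.* 125 (1996).

[25] P. Sarnak and X. Xue. Bounds for multiplicities of automorphic representations. *Duke Math. J.* 64 (1991).

[26] J. Schneider and A. Thom. Word maps with constants on symmetric groups. *Math. Nachr.* 297 (2024).
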